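# Instance-optimal matrix completion and low-rank approximation from $O(nk\log n)$ entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A=M+N$, where $M$ is an $n\times n$, rank-$k$, $\mu$-incoherent matrix and $N$ is an arbitrary fixed matrix. We give a polynomial-time algorithm that sees $O(\mu nk\log n)$ random entries of $A$ and recovers $M$ with Frobenius error $O(\|N\|_F)$, up to an exponentially small precision term. Both the sample size and the error are optimal. A second algorithm attains this error from $\tilde O(\mu nk)$ entries in time $\tilde O(n\mu^2k^2)$. The method also applies to non-uniform sampling. For every matrix, $O(nk(\log n+\varepsilon^{-2}))$ entries sampled by ridge leverage scores yield a $(1+\varepsilon)$-optimal rank-$k$ approximation.

## 1. Introduction

Cohen, Musco and Musco [CMM17] showed that a few columns, sampled by ridge leverage scores, give a relative-error low-rank approximation of any matrix. They asked whether their technique could remove the assumptions needed when one samples individual *entries*. The entrywise method they refer to [BJS15] uses $\tilde O(nk^3\kappa^2/\varepsilon^2)$ entries, where $\kappa=\sigma_1/\sigma_k$.

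The underlying problem is matrix completion with arbitrary noise.

**Without noise**, the problem is understood. Candès and Tao [CT10] proved that $\Omega(\mu nk\log n)$ uniform samples are necessary. Ding and Chen [DC20] came within a factor $\log(\mu k)$ of this. Hariri [H26] and Yan et al. [Y+26] recently proved that nuclear-norm minimization attains it. Cai, Lu and You [CLY26] obtain near-optimal bounds for nonconvex methods. Under leverage-score sampling, $O(nk\log^2 n)$ entries determine any rank-$k$ matrix [CBSW15].

**With arbitrary noise** of Frobenius norm $\Delta$, much less was known. Candès and Plan [CP10] obtain error about $\sqrt n\,\Delta$. The relative bound of [ZYJZ15] also has a dimension-dependent factor. The best bound I know is $k^{1.5+o(1)}\Delta$, due to Kelner, Li, Liu, Sidford and Tian [KLLST23], who note that they know no information-theoretic barrier to $O(\Delta)$.

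The table compares these results for $\mu=O(1)$.

| | samples | time | error |
|---|---|---|---|
| [CP10] | $\tilde O(nk)$ | polynomial | $\sqrt n\,\Delta$ |
| [KLLST23] | $\tilde O(nk^{2+o(1)})$ | $\tilde O(nk^{3+o(1)})$ | $k^{1.5+o(1)}\Delta$ |
| [H26], [Y+26] | $O(nk\log n)$ | polynomial | exact when $\Delta=0$ |
| **Theorem 1** | $O(nk\log n)$ | polynomial | $O(\Delta)$ |
| **Theorem 3** | $\tilde O(nk)$ | $\tilde O(nk^2)$ | $8\Delta$ |

### Setting

Matrices are real and $m\times n$, and $d=m+n$. We write $H_k$ for a best rank-$k$ approximation of $H$. The symbols $C$ and $\lesssim$ refer to absolute constants.

Fix known *scores* $a\in(0,1]^m$ and $b\in(0,1]^n$, and put $K=\lceil\max(\sum_i a_i,\sum_j b_j)\rceil$. Let $\mathcal M$ be the set of matrices $M$ whose column-space and row-space projectors $Q_M,P_M$ satisfy
$$(Q_M)_{ii}\le a_i,\qquad (P_M)_{jj}\le b_j\qquad\text{for all }i,j .$$
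A *sample of rate $L$* reveals each entry independently with probability
$$p_{ij}=\min\{1,\;L(a_i+b_j)\}.$$
Its expected size is at most $LKd$. Uniform sampling of a $\mu$-incoherent rank-$k$ matrix is the case $a_i=\mu k/m$, $b_j=\mu k/n$. The matrix $A$ is always fixed before the sample is drawn.

### Results

**Theorem 1 (optimal recovery).** Let $A=M+N$ with $M\in\mathcal M$ and $N$ arbitrary. Let $R\ge\|M\|_F$, an integer $B\ge1$, and $\delta\in(0,1/2]$ be given. Suppose $L\ge C\log(dB/\delta)$. From a rate-$L$ sample of $A$, a polynomial-time algorithm computes $\widehat M$ such that, with probability at least $1-\delta$,
$$\|\widehat M-M\|_F\le C\|N_K\|_F+C\sqrt{\frac{\log(1/\delta)}{L}}\;\|N\|_F+2^{-B}R .$$
In particular, the error is $O(\|N\|_F)+2^{-B}R$. The algorithm needs no information about $N$.

The last term is a precision term: taking $B=d^{10}$ changes the sample size only by a constant factor. Section 7 shows that the factor $\log d$ and both noise terms are necessary. If $M$ has rank $k$, truncating $\widehat M$ to rank $k$ at most doubles the error.

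As a special case, take $m=n$, uniform sampling with probability $p\ge C\mu k\log n/n$, and independent $\mathcal N(0,\sigma^2)$ noise. Then $\|N_K\|_F\lesssim\sigma\sqrt{Kn}$ and $\|N\|_F\lesssim\sigma n$ with high probability. The error is therefore $O(\sigma\sqrt{\mu kn/p})$ plus the precision term, with probability $0.9$. For $\mu=O(1)$ this is the minimax rate, at every noise level and condition number. In comparison, the bounds of [KLT11, NW12] do not vanish with $\sigma$, and those of [KMO10, CCFMY20] depend on the condition number.

For the next result, put $\lambda=\|A-A_k\|_F^2/k$. The row ridge leverage scores of $A$ are $\tau_i=(A(A^\top A+\lambda I)^+A^\top)_{ii}$, and the column scores $\tau_j'$ are those of $A^\top$. Each family sums to at most $2k$ and can be approximated in nearly input-sparsity time [CMM17].

**Theorem 2 (relative error for every matrix).** Let $A$ be any matrix, $R\ge\|A\|_F$, and $\varepsilon\in(0,1)$. Suppose that either

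1. $a_i\ge\min(1,2\tau_i)$ and $b_j\ge\min(1,2\tau'_j)$ for all $i,j$; or
2. $A_k\in\mathcal M$.

Suppose $L\ge C(\log(dB)+\varepsilon^{-2})$. From a rate-$L$ sample, a polynomial-time algorithm computes $\widetilde A$ of rank at most $k$ such that, with probability at least $0.9$,
$$\|A-\widetilde A\|_F^2\le(1+\varepsilon)\|A-A_k\|_F^2+4^{-B}R^2 .$$

Condition 1 can always be met with $K=O(k)$. So ridge leverage scores do remove all assumptions on $A$ from entrywise sampling, as [CMM17] asked.

**Theorem 3 (fast recovery).** Let $A=M+N$ with $M\in\mathcal M$, and suppose all scores are at least $1/d$. Let $R\ge\|M\|_F$ and $\Delta\ge\|N\|_F$ be given, with $R\ge\Delta>0$. Put $\ell=\lceil\log_2(dR/\Delta)\rceil+10$. From a sample of rate $C\ell^7$, an algorithm running in time $dK^2\ell^{O(1)}$ computes a factored matrix $\widehat M$ with $\|\widehat M-M\|_F\le8\Delta$, with probability at least $0.9$.

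We work in real arithmetic and treat singular value decompositions (SVDs) and semidefinite programs as exact primitives. "Polynomial" means polynomial in $d$, $B$ and $L$. Theorem 3 uses no semidefinite programs.

### The idea

The difference of two incoherent matrices need not be incoherent: it can be a single row. This is the usual obstacle in matrix completion.

However, if $X$ and $M$ are incoherent, the component of $M-X$ *normal to the tangent space at $X$* is incoherent in a convex sense, on the scale $\|M-X\|_F$ (Lemma 5). Sampling noise has small correlation with this convex set, with no logarithmic loss and no bound on individual entries (Lemma 6). One convex program and a sample of *constant* rate therefore reduce the error by a constant factor.

A rounding argument then lets us reuse $O(\log d)$ such samples for polynomially many steps. This removes the dependence on the condition number.

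## 2. Preliminaries

**Splitting a sample.** A rate-$L$ sample can simulate independent samples of rates $L_1,\dots,L_s$ whenever $\sum_t L_t\le L$. Indeed, the required pattern $x\in\{0,1\}^s$ of observations of entry $(i,j)$ is nonzero with probability at most $p_{ij}$. If the entry is observed, assign it each nonzero pattern $x$ with probability $\Pr(x)/p_{ij}$. Otherwise assign it the zero pattern.

**The basic estimator.** For a sample $\Omega$, let $\mathcal R(H)$ have entries $H_{ij}/p_{ij}$ on $\Omega$ and zero elsewhere. Given $X$ independent of $\Omega$, put
$$\widehat A=X+\mathcal R(A-X),\qquad Z=\widehat A-A .$$
Given $X$, the entries of $Z$ are independent and centered, and they vanish where $p_{ij}=1$. Hence
$$\sum_{i,j}(a_i+b_j)\,\mathbb E Z_{ij}^2\le\|A-X\|_F^2/L. \tag{1}$$

**Standard facts.** Below, $\epsilon_i$ are independent random signs.

- **(F1) Little Grothendieck inequality** [N98]. If $H,S\succeq0$ and $S_{ii}\le1$ for all $i$, then $\langle H,S\rangle\le\frac\pi2\max_{x\in\{\pm1\}^m}x^\top Hx$.
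- **(F2) Symmetrization and contraction** [LT91]. Independent random vectors in a normed space satisfy $\mathbb E\|\sum(\xi_i-\mathbb E\xi_i)\|^2\le4\,\mathbb E\|\sum\epsilon_i\xi_i\|^2$. For bounded $\mathcal T\subset\mathbb R^m$,
$$\mathbb E\sup_{t\in\mathcal T}\Big(\sum\epsilon_i|t_i|\Big)^2\le4\,\mathbb E\sup_{t\in\mathcal T}\Big(\sum\epsilon_it_i\Big)^2 .$$
- **(F3) Matrix Bernstein inequality** [T12]. Let $H$ have independent centered entries bounded by $\sigma$, with the variances in each row and column summing to at most $v$. Then $\Pr(\|H\|_2\ge t)\le d\exp(-t^2/(2v+2\sigma t/3))$.
- **(F4) Subspace iteration** ([HMT11, Theorems 9.2 and 10.6] with Markov's inequality). Let $s\ge2$ and $\ell\ge\log_2d$. In time $O(\ell(s\,\mathrm{nnz}(H)+ds^2))$ one finds a projector $\Pi_0$ of rank at most $2s$ with $\|(I-\Pi_0)H\|_2\le2\sigma_{s+1}(H)$, except with probability $2^{-10\ell}$.

All projectors are orthogonal. Facts (F3) and (F4) are used only for Theorem 3.

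## 3. Three lemmas

### Making an estimate incoherent

**Lemma 4.** Given $Y$, one can compute projectors $Q,P$ with $Q_{ii}\le16a_i$ and $P_{jj}\le16b_j$ such that $X=QYP$ satisfies
$$\|X-M\|_F\le10\|Y-M\|_F\qquad\text{for every }M\in\mathcal M .$$
If $Y$ is given by a rank-$s$ factorization, the cost is $O(ds^2)$.

*Proof.* We construct $P$; the construction of $Q$ is symmetric. Take a thin SVD $Y=U\Sigma V^\top$ with $\sigma_1\ge\sigma_2\ge\cdots$.

Fix $j$ and put $v=V^\top e_j$. If $\|v\|^2\le4b_j$, set $w_j=v$. Otherwise set $w_j=\Theta v$, where
$$\Theta=\mathrm{diag}(1,\dots,1,\theta,0,\dots,0),$$
with $\theta\in[0,1]$ and its position $l$ chosen so that $\|w_j\|^2=4b_j$. We claim that
$$\|\Sigma(v-w_j)\|\le2\|\Sigma(v-w)\|\qquad\text{whenever }\|w\|^2\le b_j. \tag{2}$$
Only the second case needs proof. There, $\|\Sigma(v-w)\|\ge\sigma_l\|\Theta(v-w)\|\ge\sigma_l\sqrt{b_j}$. Also
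$$\|\Sigma(I-\Theta)v\|\le\|\Sigma(v-w)\|+\|\Sigma(I-\Theta)w\|\le\|\Sigma(v-w)\|+\sigma_l\sqrt{b_j}.$$
Together these give (2).

Let $W$ have columns $w_j$ and put $D=V^\top-W$. Apply (2) with $w=V^\top P_Me_j$ and sum the squares over $j$:
$$\|\Sigma D\|_F\le2\|Y(I-P_M)\|_F\le2\|Y-M\|_F .$$

Let $J$ be the spectral projector of $DD^\top$ for eigenvalues at most $1/4$. Let $P$ project onto the row space of $JW$. For $x$ in the range of $J$,
$$\|x^\top W\|\ge\|x\|-\|x^\top D\|\ge\|x\|/2,\qquad |x^\top w_j|\le2\sqrt{b_j}\,\|x\| .$$
So every unit vector in the range of $P$ has $j$th coordinate at most $4\sqrt{b_j}$ in absolute value. That is, $P_{jj}\le16b_j$.

Next, $\Sigma V^\top-\Sigma JW=\Sigma(I-J)V^\top+\Sigma JD$. Since $I-J\preceq4DD^\top$ and $JDD^\top J\preceq DD^\top$,
$$\|Y(I-P)\|_F\le\|\Sigma V^\top-\Sigma JW\|_F\le3\|\Sigma D\|_F\le6\|Y-M\|_F .$$
With the same bound for $Q$, we get $\|Y-QYP\|_F\le6\sqrt2\,\|Y-M\|_F$. The triangle inequality finishes the proof. ∎

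### A convex set containing the error

Call a matrix $\Lambda$ with $m$ rows *$a$-flat* if $\|\Lambda\|_2\le1$ and its $i$th row has squared norm at most $a_i$ for every $i$. Define
$$\|G\|_a=\min\{\|\Gamma\|_F:\ G=\Lambda\Gamma,\ \Lambda\text{ is }a\text{-flat}\},\qquad \|G\|_\diamond=\max(\|G\|_a,\|G^\top\|_b).$$
Taking Gram matrices gives
$$\|G\|_a^2=\min\left\{\operatorname{tr}S':\ \begin{pmatrix}S&G\\G^\top&S'\end{pmatrix}\succeq0,\ \ S\preceq I,\ \ S_{ii}\le a_i\right\}.$$
So $\|\cdot\|_\diamond$ is a norm with a semidefinite representation. Let $\|\cdot\|_{\rm w}$ be its dual norm. From the definition,
$$\|G\|_F\le\|G\|_\diamond,\qquad\|G\|_{\rm nuc}\le\sqrt K\,\|G\|_\diamond. \tag{3}$$

Given $Q,P,X$ from Lemma 4, write
$$H^\perp=(I-Q)H(I-P),\qquad H^\parallel=H-H^\perp,\qquad\|H\|_{\rm loc}^2=\|H^\parallel\|_F^2+\|H^\perp\|_\diamond^2 .$$
The first two maps are complementary orthogonal projections for the trace inner product.

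**Lemma 5.** Every $G$ satisfies $\|G^\perp\|_\diamond\le5\|G\|_\diamond$. Every $M\in\mathcal M$ satisfies $\|M^\perp\|_\diamond\le5\|M-X\|_F$, and hence $\|M-X\|_{\rm loc}\le6\|M-X\|_F$.

*Proof.* If $\Lambda$ is $a$-flat, row $i$ of $(I-Q)\Lambda$ has norm at most $\sqrt{a_i}+\|Qe_i\|\le5\sqrt{a_i}$. So $(I-Q)\Lambda/5$ is $a$-flat. With the symmetric statement for $P$, this proves the first claim.

For the second, $X(I-P)=0$ gives
$$M^\perp=\big[(I-Q)Q_M\big]\,\big[(M-X)(I-P)\big].$$
Since $Q_M$ is $a$-flat, $\|M^\perp\|_a\le5\|M-X\|_F$. The transpose is treated in the same way. Finally, $(M-X)^\perp=M^\perp$. ∎

### The sampling noise

**Lemma 6.** If $Z$ has independent centered entries, then
$$\mathbb E\|Z\|_{\rm w}^2\le100\pi\sum_{i,j}(a_i+b_j)\,\mathbb EZ_{ij}^2 .$$

*Proof.* By (F2), at the cost of a factor $4$ we may multiply the entries by independent signs $\epsilon_{ij}$. Condition on the original entries $z_{ij}$. Let $\alpha_i$ and $\beta_j$ be the Euclidean norms of row $i$ and column $j$, and discard zero rows and columns.

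Split $(\epsilon_{ij}z_{ij})=Z'+Z''$, where $Z'$ keeps the entries with $\alpha_i\ge\beta_j$. The rows $Z_i'$ of $Z'$ are independent. Put $v=\sum_ia_i\alpha_i^2$.

Any $G$ with $\|G\|_\diamond\le1$ can be written as $\Lambda\Gamma$ with $\Lambda$ $a$-flat and $\|\Gamma\|_F\le1$. Then $\langle Z',G\rangle^2\le\langle Z'Z'^\top,\Lambda\Lambda^\top\rangle$. By (F1), $\|Z'\|_{\rm w}^2\le\frac\pi2W^2$, where
$$W=\max_{x\in\{\pm1\}^m}\Big\|\sum_ix_i\sqrt{a_i}Z_i'\Big\|=\sup_{\|y\|\le1}f(y),\qquad f(y)=\sum_i\sqrt{a_i}\,|\langle Z_i',y\rangle| .$$

For fixed $y$ with $\|y\|\le1$, Cauchy–Schwarz gives
$$\mathbb Ef(y)\le\sum_i\sqrt{a_i}\,\alpha_i\Big(\sum_{j:\beta_j\le\alpha_i}\frac{z_{ij}^2y_j^2}{\alpha_i^2}\Big)^{1/2}\le\sqrt v\,\Big(\sum_jy_j^2\sum_i\frac{z_{ij}^2}{\beta_j^2}\Big)^{1/2}\le\sqrt v .$$
By both parts of (F2),
$$\mathbb E\sup_{\|y\|\le1}\big(f(y)-\mathbb Ef(y)\big)^2\le16\,\mathbb E\Big\|\sum_i\epsilon_i\sqrt{a_i}Z_i'\Big\|^2\le16v .$$
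Hence $\mathbb EW^2\le25v$ and $\mathbb E\|Z'\|_{\rm w}^2\le\frac{25\pi}2\sum_i a_i\alpha_i^2$.

Using the factorization of $G^\top$ instead gives $\mathbb E\|Z''\|_{\rm w}^2\le\frac{25\pi}2\sum_j b_j\beta_j^2$. Therefore
$$\mathbb E\|Z'+Z''\|_{\rm w}^2\le25\pi\sum_{i,j}(a_i+b_j)z_{ij}^2 .$$
Average over $z$ and restore the factor $4$. ∎

For the sampling noise $Z=\widehat A-A$, define $\zeta^2=\|Z^\parallel\|_F^2+\|Z\|_{\rm w}^2$. We have
$$\mathbb E\|Z^\parallel\|_F^2\le\mathbb E\|QZ\|_F^2+\mathbb E\|ZP\|_F^2=\sum_{i,j}(Q_{ii}+P_{jj})\,\mathbb EZ_{ij}^2 .$$
Also $\langle Z,H\rangle=\langle Z^\parallel,H^\parallel\rangle+\langle Z,H^\perp\rangle$. By (1) and Lemma 6,
$$|\langle Z,H\rangle|\le\zeta\|H\|_{\rm loc}\ \text{ for all }H,\qquad\mathbb E\zeta^2\le331\,\|A-X\|_F^2/L. \tag{4}$$

## 4. Proof of Theorem 1

Write $\nu=\|N_K\|_F$.

### One step

Given an estimate $Y$, compute $Q,P,X$ by Lemma 4. Form $\widehat A$ from a fresh sample of rate $L'$, and return
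$$Y^+=\arg\min_G\ \|\widehat A-G\|_F^2+\gamma\|G-X\|_{\rm loc}^2 .$$
This is a semidefinite program.

**Lemma 7.** There are absolute constants $\gamma>0$ and $L_0\ge1$ such that, for $L'\ge L_0$,
$$\mathbb E\|Y^+-M\|_F^2\le\tfrac1{144}\|Y-M\|_F^2+C\big(\nu^2+\|N\|_F^2/L'\big).$$

*Proof.* For any $H$, the matrix $H^\parallel$ has rank at most $\operatorname{tr}Q+\operatorname{tr}P\le32K$. By (3), $\|H\|_F\le\|H\|_{\rm loc}$ and $\|H\|_{\rm nuc}\le\sqrt{33K}\,\|H\|_{\rm loc}$. Since $\|N-N_K\|_2\le\nu/\sqrt K$,
$$\langle N,H\rangle\le\nu\|H\|_F+\frac{\nu}{\sqrt K}\|H\|_{\rm nuc}\le7\nu\|H\|_{\rm loc}.$$

Put $s=\|M-X\|_{\rm loc}$ and $t=\|Y^+-X\|_{\rm loc}$. Compare the objective at $Y^+$ and at $M$, using $\widehat A=M+N+Z$:
$$\begin{aligned}\|Y^+-M\|_F^2&\le2\langle N+Z,\,Y^+-M\rangle+\gamma s^2-\gamma t^2\\&\le2(\zeta+7\nu)(s+t)+\gamma s^2-\gamma t^2\\&\le2(\zeta+7\nu)^2/\gamma+2\gamma s^2 .\end{aligned}$$

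Let $e=\|Y-M\|_F$. Lemmas 4 and 5 give $s\le60e$. Lemma 4 and (4) give $\mathbb E\zeta^2\lesssim(e^2+\|N\|_F^2)/L'$. Choose $\gamma$ small, and then $L_0$ large. ∎

### High probability

An *epoch of length $T$ and rate $L'$* starts from $Y_0=Y$ and performs $T$ steps with independent rate-$L'$ samples. It returns the metric median [NY83] of $Y_0,\dots,Y_{T-1}$. This is the iterate that minimizes the radius of a ball, centered at it, containing more than half of these iterates.

**Lemma 8.** There is an absolute constant $C_1\ge1$ such that, for $L'\ge L_0$, the output $Y'$ satisfies
$$\|Y'-M\|_F\le C_1\big(2^{-T/2}\|Y-M\|_F+\nu+\|N\|_F/\sqrt{L'}\big)$$
with probability at least $1-2^{-T}$.

*Proof.* Let $u$ be the larger of $2^{-T}\|Y-M\|_F^2$ and the additive term in Lemma 7. If $u=0$, every iterate equals $M$. Otherwise put $x_t=\max(1,\|Y_t-M\|_F^2/u)$. Then $x_0\le2^T$ and
$$\mathbb E[x_{t+1}\mid\text{past}]\le2+x_t/144 .$$

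Call $t$ *bad* if $x_t>144$. The right side above is at most $3x_t/144$ if $t$ is bad, and at most $3x_t$ otherwise. Let $n_t$ count the bad times before $t$. Then $3^{-t}144^{n_t}x_t$ is a supermartingale, so
$$\Pr(n_T\ge T/2)\le2^T\,3^T\,12^{-T}=2^{-T}.$$

Outside this event, more than half of the iterates lie within $12\sqrt u$ of $M$. The median's ball then has radius at most $24\sqrt u$ and contains one of them. So the median is within $36\sqrt u$ of $M$. ∎

### Phase I: reusing one epoch

Using fresh samples throughout would require rate $\Theta(B)$. We avoid this with the randomized rounding that Saks and Zhou [SZ99] used to recycle random bits.

Draw the samples for one epoch of rate $L_0$ and length $T=\lceil C\log(dB/\delta)\rceil$. With fixed tie-breaking rules, they define a deterministic map $\Phi$ from the starting estimate to the output.

Put $R_s=2^{-s}R$. For $s=1,\dots,B$, let $[\,\cdot\,]_s$ round each entry to the nearest point of a grid of spacing $R_s/d$. Each grid has an independent uniformly random shift. Set $Y^{(0)}=0$, and let $Y^{(s)}$ be the projection of $[\Phi(Y^{(s-1)})]_s$ onto the Frobenius ball of radius $3R_s$ about $Y^{(s-1)}$.

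Compare this with the ideal sequence $M^{(0)}=0$, $M^{(s)}=[M]_s$. It satisfies
$$\|M^{(s)}-M\|_F\le R_s,\qquad\|M^{(s)}-M^{(s-1)}\|_F\le3R_s .$$
The matrix $M^{(s-1)}$ is independent of the samples and of the $s$th shift, so Lemma 8 applies to it. Two numbers $x,y$ round differently on the $s$th grid with probability at most $d|x-y|/R_s$. Summing over entries and using $\sum_{i,j}|H_{ij}|\le d\|H\|_F$ gives
$$\Pr\big([\Phi(M^{(s-1)})]_s\ne M^{(s)}\big)\le2^{-T}+2C_1d^2\big(2^{-T/2}+\|N\|_F/R_s\big). \tag{5}$$

Let $s_*$ be the largest $s\le B$ with $R_s\ge32C_1d^2\|N\|_F/\delta$, or $0$ if there is none. The sum of (5) over $1\le s\le s_*$ is at most $\delta/4$.

If none of these events occurs, induction gives $Y^{(s)}=M^{(s)}$ for all $s\le s_*$. The later stages move the estimate by at most $\sum_{s>s_*}3R_s\le3R_{s_*}$. Hence
$$\|Y^{(B)}-M\|_F\le4R_{s_*}\le4\cdot2^{-B}R+256C_1d^2\|N\|_F/\delta .$$

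### Phase II: removing the polynomial factor

Run a fresh epoch of rate $L_0$ and length $\lceil C\log(d/\delta)\rceil$. By Lemma 8, except with probability $\delta/4$, the error becomes
$$e_0\le2^{-B}R+C\|N\|_F .$$
Phases I and II together use rate $O(\log(dB/\delta))$, which is at most $L/2$.

### Phase III: using the rest of the sample

Choose an integer $T_*=O(\log(1/\delta))$ with $2^{-T_*}\le\delta/4$ and $C_12^{-T_*/2}\le1/2$. Let $J\ge0$ be maximal with $2^{J+1}L_0(T_*+1)\le L/2$. For $j=0,\dots,J$, run a fresh epoch of rate $2^jL_0$ and length $T_*+J-j$.

These epochs have total rate at most $L/2$ and total failure probability at most $\delta/2$. When they succeed, the errors satisfy
$$e_{j+1}\le e_j/2+C_1\big(\nu+2^{-j/2}\|N\|_F\big).$$
Therefore $e_{J+1}\le2^{-B}R+C(\nu+2^{-J/2}\|N\|_F)$. Since $2^J\gtrsim L/\log(1/\delta)$, Theorem 1 follows. ∎

## 5. Proof of Theorem 2

Put $\Delta=\|A-A_k\|_F$ and $\xi=2^{-B}R$. We first show that
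$$A_k=M+G_0,\qquad M\in\mathcal M,\qquad\|G_0\|_\diamond\le\sqrt2\,\Delta,\qquad\|M\|_F\le R. \tag{6}$$

Under condition 2, take $G_0=0$.

Under condition 1, write the SVD as $A=\sum_l\sigma_lu_lv_l^\top$ with all $\sigma_l>0$. Then
$$\tau_i=\sum_l\frac{\sigma_l^2}{\sigma_l^2+\lambda}\,u_l(i)^2 .$$
Let $M$ consist of the terms with $l\le k$ and $\sigma_l^2>\lambda$. Then $(Q_M)_{ii}\le\min(1,2\tau_i)\le a_i$, and likewise for $P_M$. The remaining terms of $A_k$ factor as $G_0=\Lambda\Gamma$, where $\Lambda$ has columns $\sigma_l(\sigma_l^2+\lambda)^{-1/2}u_l$. This $\Lambda$ is $a$-flat, and $\|\Gamma\|_F^2\le2k\lambda=2\Delta^2$. The transpose is treated in the same way. This proves (6).

By (3) and (6), $\|A-M\|_F\lesssim\Delta$. Apply Theorem 1 with $\delta=1/20$, followed by Lemma 4. With probability at least $0.95$ we obtain $Q,P,X$ with $\|M-X\|_F\lesssim\Delta+\xi$. Condition on this event. Lemma 5 and (6) give
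$$s:=\|A_k-X\|_{\rm loc}\lesssim\Delta+\xi,\qquad\|A-X\|_F\lesssim\Delta+\xi. \tag{7}$$

To control the rank, use the squared spectral $k$-support norm [MPS14]:
$$\psi(G)=\min\left\{\operatorname{tr}S':\ \begin{pmatrix}S&G\\G^\top&S'\end{pmatrix}\succeq0,\ \ S\preceq I,\ \ \operatorname{tr}S\le k\right\}.$$
Taking $S$ to be the column-space projector of $A_k$ shows that $\psi(A_k)\le\|A_k\|_F^2$.

Let $\eta$ be a small constant multiple of $\varepsilon$. Form $\widehat A$ from a fresh sample of rate $\eta^{-2}$. Let $G$ minimize
$$\psi(G)-2\langle\widehat A,G\rangle+\eta\|G-X\|_{\rm loc}^2,$$
and let $S$ attain $\psi(G)$.

The eigenvalues of $S$ lie in $[0,1]$ and sum to at most $k$. As in [WK08], we can therefore sample a projector $\Pi$ of rank at most $k$ with $\mathbb E\Pi=S$. To do so, lay the eigenvalues end to end as intervals, and select the eigenvectors whose intervals meet a randomly shifted copy of $\mathbb Z$. Output
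$$\widetilde A=\Pi S^+G .$$

The semidefinite constraint implies $G=SS^+G$ and $S'\succeq G^\top S^+G$. Hence $\mathbb E_\Pi\widetilde A=G$ and $\mathbb E_\Pi\|\widetilde A\|_F^2\le\psi(G)$. Put $t=\|G-X\|_{\rm loc}$ and compare the objective at $G$ and at $A_k$:
$$\begin{aligned}\mathbb E_\Pi\|A-\widetilde A\|_F^2&\le\|A\|_F^2-2\langle A,G\rangle+\psi(G)\\&\le\Delta^2+2\langle Z,G-A_k\rangle+\eta s^2-\eta t^2\\&\le\Delta^2+2\zeta^2/\eta+2\eta s^2 .\end{aligned}$$

By (4) and (7), the excess $\|A-\widetilde A\|_F^2-\Delta^2$ has expectation $O(\eta(\Delta^2+\xi^2))$. It is nonnegative because $\widetilde A$ has rank at most $k$. By Markov's inequality, it is at most $\varepsilon\Delta^2+\xi^2$ with probability at least $0.95$. ∎

## 6. Proof of Theorem 3

We replace the semidefinite program by two rounds of singular value thresholding. Separating heavy rows and columns before taking an SVD is an idea from [KMO10, KLLST23]. Here we threshold them at their own scale and do not discard them.

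### Thresholding at several scales

Suppose the rows and columns of a matrix $H$ have *levels* $\alpha_i,\beta_j$. These are powers of two taking $O(\ell)$ distinct values. For each value $\sigma$, form the two rectangles
$$\{i:\alpha_i=\sigma\}\times\{j:\beta_j\le\sigma\},\qquad\{i:\alpha_i<\sigma\}\times\{j:\beta_j=\sigma\}.$$
These rectangles partition the entries.

To *threshold $H$ with parameter $\theta$*, replace each block $H_{\mathsf r}$ of level $\sigma$ by $H'_{\mathsf r}=\Pi H_{\mathsf r}$. Here $\Pi$ is any projector such that all nonzero singular values of $H'_{\mathsf r}$ exceed $\theta\sigma$ and $\|H_{\mathsf r}-H'_{\mathsf r}\|_2\le3\theta\sigma$. Exact SVD truncation at $\theta\sigma$ is one such choice.

With $\omega^2=\sum_ia_i\alpha_i^2+\sum_jb_j\beta_j^2$, the resulting matrix $H'$ satisfies
$$\langle H-H',H'\rangle=0,\qquad\|H-H'\|_{\rm w}\lesssim\theta\sqrt\ell\,\omega. \tag{8}$$

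The first identity holds block by block. For the second, suppose $D$ is supported on the rows in a set $I$ and $\Lambda$ is $a$-flat. Then
$$\|\Lambda^\top D\|_F\le\|D\|_2\Big(\sum_{i\in I}a_i\Big)^{1/2},$$
so the right side bounds $\|D\|_{\rm w}$. Use this for rectangles of the first kind, and its transpose for those of the second kind. Then sum over the $O(\ell)$ rectangles by Cauchy–Schwarz.

### The fast step

Suppose $\|Y-M\|_F\le\rho$ for a known $\rho\ge8\Delta$. We construct $Y^+$ with $\|Y^+-M\|_F\le\rho/2$, except with probability $1/(20\ell)$.

Compute $Q,P,X$ by Lemma 4 and put $E=A-X$, so that $\|E\|_F\le11\rho$. Take a fresh sample of rate $L'=C_2\ell^6$, where $C_2$ is a large constant. Write
$$\mathcal R(E)=E+Z=E^{\rm full}+H,$$
where $E^{\rm full}$ consists of the entries with $p_{ij}=1$. Each such entry has $a_i\ge1/(2L')$ or $b_j\ge1/(2L')$, so $E^{\rm full}$ has rank at most $4KL'$.

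**First thresholding.** Let $\alpha_i$ be $\max(\|H_{i\cdot}\|,\ \rho/\sqrt{KL'})$, rounded up to a power of two. Define $\beta_j$ in the same way from the columns. We have $\mathbb E\sum(a_i+b_j)H_{ij}^2\le\|E\|_F^2/L'$. By (4) and Markov's inequality,
$$\zeta^2+\omega^2\lesssim\ell\rho^2/L' \tag{9}$$
except with probability $1/(40\ell)$. All scores are at least $1/d$, so on this event the levels belong to a fixed set of $O(\ell)$ values.

Fix one such value $\sigma$. Let $E^\sigma$ keep the entries of $E$ with $p_{ij}<1$ and $|E_{ij}|/p_{ij}\le\sigma$. Call row $i$ *heavy* if $\sum_j(E^\sigma_{ij})^2/p_{ij}>C\ell\sigma^2$, and define heavy columns likewise. These definitions do not depend on the new sample. Except with probability $2d\cdot2^{-10\ell}$, both of the following hold.

- Every heavy row or column of $\mathcal R(E^\sigma)$ has norm greater than $\sigma$. This is the Chernoff bound: its squared norm is a sum of independent terms in $[0,\sigma^2]$ with mean above $C\ell\sigma^2$.
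- On the remaining rows and columns, $\|\mathcal R(E^\sigma)-E^\sigma\|_2\le C_3\ell\sigma$, by (F3).

The rows and columns of $H$ meeting a level-$\sigma$ rectangle $\mathsf r$ have norm at most $\sigma$. So none of them is heavy, and $H=\mathcal R(E^\sigma)$ on $\mathsf r$. With $\theta_1=2C_3\ell$, we obtain
$$\|H_{\mathsf r}-E^\sigma_{\mathsf r}\|_2\le\theta_1\sigma/2. \tag{10}$$

Threshold $H$ with parameter $\theta_1$, and put $F=E^{\rm full}+H'$. By (10) and Weyl's inequality, each nonzero singular value of $\Pi H_{\mathsf r}$ is at most twice the corresponding singular value of $\Pi E^\sigma_{\mathsf r}$. So $\|H'\|_F\le2\|E\|_F$. Also $F-E=Z-(H-H')$. By (8) and (9),
$$\|F\|_F\lesssim\rho,\qquad\|F-E\|_{\rm w}\lesssim\ell^2\rho/\sqrt{L'}. \tag{11}$$

**Second thresholding.** Give row $i$ of $F^\perp$ the level $\max(\|F^\perp_{i\cdot}\|/\sqrt{a_i},\ \rho/\sqrt K)$, rounded up to a power of two. Treat the columns likewise, using $b_j$. There are $O(\ell)$ levels, and now $\omega\lesssim\rho$.

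Threshold $F^\perp$ by exact SVD truncation with $\theta_2=c/\sqrt\ell$, where $c<1$ is a small constant. Call the result $G$.

In a block $G_{\mathsf r}=U\Sigma V^\top$ of level $\sigma$, we have $U=(F^\perp)_{\mathsf r}V\Sigma^{-1}$. So row $i$ of $U$ has norm at most $\sqrt{a_i}/\theta_2$, and $\theta_2U$ is $a$-flat. Likewise $\theta_2V$ is $b$-flat. Thus $\|G_{\mathsf r}\|_\diamond\le\|G_{\mathsf r}\|_F/\theta_2$. Summing over blocks and using (8),
$$\|G\|_\diamond\lesssim\ell\rho/c,\qquad\langle F^\perp-G,G\rangle=0,\qquad\|F^\perp-G\|_{\rm w}\lesssim c\rho. \tag{12}$$

**The update.** Set
$$Y^+=X+\mathcal R(E)^\parallel+G^\perp .$$
With $D=G-M^\perp$, we have $Y^+-M=(N+Z)^\parallel+D^\perp$. Since $E^\perp=M^\perp+N^\perp$,
$$D=(G-F^\perp)+(F-E)^\perp+N^\perp .$$
Take the inner product with $D$, and use Lemma 5, (11) and (12):
$$\begin{aligned}\|D\|_F^2&=\langle M^\perp,F^\perp-G\rangle+\langle D^\perp,F-E\rangle+\langle D,N^\perp\rangle\\&\le C\Big(c+\frac{\ell^3}{c\sqrt{L'}}\Big)\rho^2+\Delta\|D\|_F .\end{aligned}$$
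Choose $c$ small and then $C_2$ large, so that $\|D\|_F\le\Delta+\rho/8$ and $\zeta\le\rho/8$. Then
$$\|Y^+-M\|_F\le2\Delta+\rho/4\le\rho/2 .$$

### Iteration and running time

Start with $Y=0$ and $\rho=R$, and repeat the step, halving $\rho$, until $\rho<8\Delta$. There are at most $\ell$ steps, of total rate $O(\ell^7)$.

Below, $\tilde O$ hides powers of $\ell$. With probability at least $0.99$ the sample has $\tilde O(dK)$ entries. Evaluating $X$ on them and forming $\mathcal R(E)^\parallel$ costs $\tilde O(dK^2)$.

By (10) and the lower bound on the levels, each sparse block $H_{\mathsf r}$ has at most $s=O(KL')$ singular values above $\theta_1\sigma$. Apply (F4) with this $s$, and truncate the SVD of $\Pi_0H_{\mathsf r}$ at $\theta_1\sigma$. This gives a valid projector $\Pi$ in time $\tilde O(dK^2)$. Summed over all levels, the failure probabilities of (F4) and (10) are below $1/(40\ell)$.

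The matrices $F$, $G$ and $Y^+$ have rank $\tilde O(K)$ and are kept in factored form. Lemma 4 resets the rank to at most $16K$ in every step. So all remaining operations also cost $\tilde O(dK^2)$. ∎

## 7. Optimality and limitations

We use the block construction of [CT10]. Let $m=n=kq$ and $a_i=b_j=1/q$, so that $K=k$ and $p=2L/q$. Assume $p\le1/2$. Let $M$ be block diagonal with $k$ blocks of size $q\times q$. Within its block, row $i$ is constant and equal to $ts_i$, where the $s_i$ are independent random signs. Then $M\in\mathcal M$.

**The logarithm is necessary.** Take $N=0$. Each row independently has no observed entry in its block with probability $(1-p)^q\ge e^{-4L}$. If $L\le\frac18\ln n$, then with high probability there are $\Omega(\sqrt n)$ such rows. Their signs can only be guessed, and one wrong guess costs at least $\|M\|_F/\sqrt n$.

**The term $\|N\|_F/\sqrt L$ is necessary.** Take $L\ge\ln n$ and $t=L^{-1/2}$, and put standard Gaussian noise on the blocks. With probability at least $1/2$, a row has at most $4L$ observed entries in its block. Any test then misjudges its sign with constant probability. The signs remain independent given the data. So with high probability every estimator has squared error $\gtrsim nq/L\asymp\|N\|_F^2/L$. Meanwhile $\|N_K\|_F^2\lesssim kq$, which is only $O(p)$ times as large.

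**The term $\|N_K\|_F$ is necessary.** Even with every entry visible, $A=M\in\mathcal M$ can be read either as signal $M$ with no noise, or as signal $0$ with noise $M$.

Three questions remain open. I do not know whether $\varepsilon^{-2}$ in Theorem 2 can be reduced to $\varepsilon^{-1}$. The $(1+\varepsilon)$ guarantee currently needs semidefinite programming, while the fast algorithm gives a constant factor. Finally, the optimal sample size of Theorem 1 and the running time of Theorem 3 are attained by different algorithms.
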